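\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem*{inthm}{Theorem}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{prop}[mydef]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fun}{\mathbb{F}_1}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fF}{\mathfrak{F}}
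\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\bal}{{\boldsymbol{\alpha}}}
\newcommand{\bga}{{\boldsymbol{\gamma}}}
\newcommand{\ray}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Cohomological Hall algebras of toric surfaces]{Cohomological Hall algebras of toric surfaces and sheaves over $\fun$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the localized equivariant cohomological Hall algebra $\bH_X$ of all coherent sheaves, of arbitrary rank, on a smooth projective toric surface $X$. It is topologically generated by classes attached to points, to line bundles on the boundary curves, and to line bundles on $X$. It embeds into a graded version of the Hall algebra of $X$ over $\fun$ introduced by Jun and Szczesny, twisted by an equivariant Euler form. The image is the closure of the subalgebra generated by explicit polynomial functions on skew shapes. When $X$ is del Pezzo, for instance $X=\PP^2$, we also describe the algebra before localization, and recover the non-equivariant algebra of Kapranov and Vasserot by specialization.
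\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective toric surface over $\CC$, with torus $T$ and character lattice $M$. Two quite different Hall algebras have been attached to $X$. The cohomological Hall algebra of Kapranov and Vasserot \cite{KV} is the Borel--Moore homology of the stack of all coherent sheaves on $X$, which is singular and of infinite type. The Hall algebra of Jun and Szczesny \cite{JS} is defined over $\fun$, and involves only sheaves glued from skew Young diagrams. The purpose of this paper is to show that a graded and twisted form of the second algebra computes the first. We begin by reviewing what is known about each.

\subsection{Hall algebras of surfaces}

The cohomological Hall algebra (COHA) of a smooth surface was constructed in \cite{KV,PS}. Its subalgebra of zero-dimensional sheaves was studied for $\mathbb{A}^2$ by Schiffmann--Vasserot \cite{SV1} and for cotangent bundles of curves by Minets \cite{Mi}. It was determined for all surfaces with pure cohomology by Mellit--Minets--Schiffmann--Vasserot \cite{MMSV}. For sheaves of dimension one, Sala--Schiffmann \cite{SS} found generators in the case of Higgs sheaves. Diaconescu--Porta--Sala--Schiffmann--Vasserot \cite{DPSSV1,DPSSV2} described, in terms of Yangians, the algebra of sheaves supported on the exceptional curve of a Kleinian resolution.

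All of these results concern sheaves of rank zero. The full algebra is mentioned as an outstanding problem in the introduction of \cite{DPSSV1}. To our knowledge it has not been computed for any projective surface.

\subsection{Hall algebras over $\fun$}

A toric variety comes from a monoid scheme. Following Szczesny's work on $\PP^1$ and on point sheaves \cite{Sz1,Sz0}, Jun and Szczesny \cite{JS} defined the Hall algebra of \emph{$T$-sheaves} on this monoid scheme. These are the sheaves which are locally sums of quotients of monomial ideals. Their motivation was the hope that this combinatorial algebra would give access to the Hall algebras of varieties of dimension at least two, among them those of Kapranov and Vasserot.

There is an evident difficulty. Every locally free $T$-sheaf is a sum of line bundles, so not even the tangent bundle of $\PP^2$ exists over $\fun$. We will see that no homology class is lost on this account, provided that one records the torus weights of the $T$-sheaves.

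\subsection{Summary of main results}

Let $H_T=\Sym(M_\QQ)$, and let $\KK\supset M$ be an algebraic closure of its field of fractions. We write $\bH_X=\bigoplus_{\alpha\in K(X)}\bH_\alpha$ for the $T$-equivariant COHA over $\KK$. Each $\bH_\alpha$ is an inverse limit over the quasi-compact open substacks of the stack $\fM_\alpha$ of sheaves of class $\alpha$. A tautological class $P$ defines an element
\[
[P]_\alpha=P\cap[\fM_\alpha]^{\vir}\in\bH_\alpha .
\]
We call $\alpha$ \emph{elementary} if it is the class of a point, of a line bundle on a boundary curve, or of a line bundle on $X$.

\begin{inthm}[Theorem \ref{generation}]
The elements $[P]_\alpha$ with $\alpha$ elementary generate a dense subalgebra of $\bH_X$.
\end{inthm}

On the combinatorial side we use $T$-sheaves graded by $\KK$ in which no weight occurs twice on a chart. We call them \emph{shapes}. Let $\bF_X$ be the algebra of $\KK$-valued functions on shapes, with the product
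\begin{equation}\label{product}
(f\star g)(S)=\sum_{S'\subset S}\frac{f(S/S')\,g(S')}{e(S',S/S')}.
\end{equation}
The sum runs over subsheaves over $\fun$. The factor $e(S',S'')$ is the alternating product of the weights of the groups $\Ext^k(S',S'')$, and can be read off from the diagrams. Without it, \eqref{product} is the Hall product of \cite{JS}. A tautological class $P$ takes a value $P(S)\in\KK$ on each shape. We write $\theta_\alpha(P)$ for the resulting function on the shapes of class $\alpha$.

\begin{inthm}[Theorem \ref{main}]
The assignment $[P]_\alpha\mapsto\theta_\alpha(P)$ extends to an isomorphism of topological algebras between $\bH_X$ and the closure of the subalgebra of $\bF_X$ generated by the $\theta_\alpha(P)$ with $\alpha$ elementary.
\end{inthm}

For the toric del Pezzo surfaces there is no need to invert the equivariant parameters.

\begin{inthm}[Theorem \ref{delpezzo}]
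If $-K_X$ is ample, the equivariant COHA over $H_T$ embeds in $\bF_X$, with an explicit set of topological generators. Its quotient by the ideal generated by $M$ is the non-equivariant COHA of $X$.
\end{inthm}

Our description is by generators and a faithful realization, and we do not give a list of defining relations. We make no claim about Hall algebras over $\mathbb{F}_q$, or about varieties of dimension greater than two.

The proofs reduce, by localization, to the representations of a finite planar poset. There we use two stratifications. One comes from cutting the poset into quivers of type $A$, and gives injectivity. The other has strata built from Grassmann bundles, and gives generation.

Several of the tools are borrowed. Localizing at every semisimple element is the standard method for convolution algebras \cite{CG}. Proving generation one stratum at a time follows \cite{SV2,SS}. Proposition \ref{torsionfree} adapts the familiar stratification of the commuting variety by the orbit of one matrix. Grids of nested subspaces as in Lemma \ref{tower} appear as bioriented flags in \cite{Ci}. For points on $\mathbb{A}^2$, the evaluation of shuffle elements on skew diagrams goes back to \cite{FT}.

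\section{Graded sheaves and shapes}

In this section we describe equivariant sheaves by means of a poset, prove some vanishing statements, and define $\bF_X$.

\subsection{The poset of a toric surface}

Let $u_1,\dots,u_n$ be the primitive generators of the rays of the fan, in cyclic order, with $n\geq3$. Let $D_i$ be the boundary curves and $D=\sum D_i$, so that $\omega_X\simeq\cO(-D)$ equivariantly. We normalize the action so that the monomial with exponent $m$ has weight $m$.

Let $\cP$ be the set of $w\in(\ZZ\cup\{\infty\})^n$ having either at most one finite coordinate, or two cyclically adjacent ones. We order it coordinatewise. Its largest element is $c=(\infty,\dots,\infty)$. We write $\ray{t}{i}$ for the element whose only finite coordinate is $w_i=t$.

The finite coordinates of $w$ determine a cone $\sigma$ of the fan. For an equivariant coherent sheaf $F$ we put $F_w=\Gamma(X_\sigma,F)_m$, where $m\in M$ satisfies $\langle m,u_i\rangle=w_i$ for $u_i\in\sigma$. This defines a functor from $\cP$ to finite-dimensional vector spaces. We have $F(-D)_w=F_{w-1}$, where $1$ is subtracted from each finite coordinate.

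For $N\geq1$ let $\cP_N\subset\cP$ be the finite set on which all finite coordinates lie in $[-N,N-1]$. If all $w_i\geq-N$, let $\bar w\in\cP_N$ be obtained by replacing each coordinate $\geq N$ by $\infty$. Let $\cC_N$ be the category of functors $F$ such that $F_w=0$ if some $w_i<-N$, and $F_w\to F_{\bar w}$ is bijective otherwise. The usual description of equivariant sheaves \cite{Pe,Ko} says the following.
\begin{itemize}
\item The category of equivariant coherent sheaves is the union of the $\cC_N$.
\item A flat family over a Noetherian base lies in a single $\cC_N$, and its $F_w$ are vector bundles on the base.
\end{itemize}
The subcategory $\cC_N$ is closed under kernels, cokernels and extensions, and is equivalent to the category of representations of $\cP_N$. Membership in it is an open condition. If $F\in\cC_N$, and $F'\subset F$ has the dimension function $w\mapsto\dim F'_w$ of an object of $\cC_N$, then $F'\in\cC_N$, because $F'_w\to F'_{\bar w}$ is injective.

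Let $S_v$ be the simple object of $\cC_N$ at $v\in\cP_N$. According as $v$ has two, one or no finite coordinates, $S_v$ is the structure sheaf of a fixed point, a line bundle on some $D_i$, or a line bundle on $X$. Its class is therefore elementary.

\begin{mydef}
A \emph{graded sheaf} is a coherent sheaf which is equivariant for the torus with character group $\Gamma$, acting through $T$, for some finitely generated group $M\subset\Gamma\subset\KK$. We allow $\Gamma$ to be enlarged.
\end{mydef}

A graded sheaf is a finite sum of $T$-equivariant sheaves whose weights have been translated by elements of $\KK$. The category of graded sheaves is thus a direct sum of copies of the equivariant category, indexed by $\KK/M$. Its objects are functors on the disjoint union $\cP_\KK=(\cP\times\KK)/M$ of copies of $\cP$. We fix representatives of $\KK/M$, and use the notation $\cC_N$ for graded sheaves too. The groups $\Ext^k(E,F)$ are graded by $\KK$, and their parts $\Ext^k_0(E,F)$ of weight zero are the $\Ext$ groups of the graded category.

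\subsection{Vanishing of Ext groups}

We say that $E\in\cC_N$ is \emph{cogenerated at} $v\in\cP_N$ if, for $w\in\cP_N$, the map $E_w\to E_v$ is injective when $w\leq v$, and $E_w=0$ otherwise. For $v=c$ this means that $E$ is torsion-free.

\begin{lem}\label{ext2}
Let $E,F\in\cC_N$. Then $\Ext^2_0(E,F)=0$ in each of the following cases.
\begin{enumerate}
\item $E$ is cogenerated at some $v\neq c$, and $F_w=0$ for all $w>v$.
\item $E$ is torsion-free, and there are $i,t$ such that $E_{\ray{t-1}{i}}=0$ and $F_{\ray{t}{i}}\to F_c$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
By Serre duality we must show that every equivariant map $\phi\colon F\to E(-D)$ is zero. In case (1), each non-zero space $E(-D)_w$ has $w\leq v+1$ and injects into $E(-D)_{v+1}=E_v$. Since $F_{v+1}=0$, we get $\phi=0$. In case (2), $\phi$ vanishes at $\ray{t}{i}$. Hence it vanishes at $c$, and so everywhere.
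\end{proof}

\begin{lem}\label{simples}
Let $v,w\in\cP_N$.
\begin{enumerate}
\item $\RHom_0(S_v,S_v)=\CC$, and $\RHom_0(S_v,S_w)=0$ unless $v\leq w$.
\item The line bundle $L_v=\cO(-\sum_i\min(v_i,N)D_i)$ satisfies $\RHom_0(L_v,F)=F_v$ for all $F\in\cC_N$.
\end{enumerate}
\end{lem}

\begin{proof}
The groups $\Hom_0$ and $\Ext^1_0$ may be computed in $\cC_N$, where $L_v$ is the projective cover of $S_v$. For $\Ext^2_0(S_v,-)$ with $v\neq c$, use Lemma \ref{ext2}(1). For $S_c$ and for $L_v$, use Lemma \ref{ext2}(2) with $t=N$ and any $i$ such that $v_i=\infty$.
\end{proof}

\subsection{The twisted Hall algebra of shapes}

\begin{mydef}
A \emph{shape} is a convex subset $S\subset\cP_\KK$ whose indicator function is the dimension function of a graded sheaf. A \emph{subshape} of $S$ is a shape $S'\subset S$ which is upward closed in $S$. We then write $S/S'=S\setminus S'$.
\end{mydef}

We identify a shape with the graded sheaf having $\CC$ at each point of $S$, with identity maps between them. Its graded subsheaves are exactly its subshapes.

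Suppose that $S$ lies in one copy of $\cP$, and view it as a convex subset of $\cP_N$. Let $I$ be its upward closure in $\cP_N$, and put $J=I\setminus S$. By convexity $J$ is upward closed. Thus $S=I/J$, where $J\subset I$ are monomial fractional ideals. It follows that a shape is a $T$-sheaf in the sense of \cite{JS}, equipped with a grading. On each chart it is a sum of generalized skew shapes. (The order used in \cite{JS} is opposite to ours.)

\begin{lem}\label{shapes}
If $S'$ is a subshape of $S$, then $\RHom_0(S',S/S')=0$. Moreover $\Ext^2_0(S,S)=0$.
\end{lem}

\begin{proof}
We may work in one copy of $\cP_N$. No element of $S'$ lies below an element of $S/S'$, so the first claim follows from Lemma \ref{simples}(1).

Write $S=I/J$ as above. The first claim gives $\Ext^2_0(S,S)=\Ext^2_0(I,S)$, which is a quotient of $\Ext^2_0(I,I)$. The latter is dual to $\Hom_0(I,I(-D))$. This vanishes because $I$ is torsion-free of rank one and $\cO(-D)$ has no sections.
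\end{proof}

Write $[w]$ for the basis of the group ring $\ZZ[\KK]$, and put $e(\sum n_w[w])=\prod w^{n_w}$ when $n_0=0$. Let $\chi(E,F)\in\ZZ[\KK]$ be the character of $\RHom(E,F)$, and put $e(E,F)=e(\chi(E,F))$. By localization in $K$-theory,
\begin{equation}\label{euler}
\chi(S',S'')=\sum_\sigma(1-[-m_\sigma])(1-[-m'_\sigma])\,\overline{h_\sigma(S')}\,h_\sigma(S'').
\end{equation}
Here $\sigma$ runs over the maximal cones, and $m_\sigma,m'_\sigma$ are the weights of the coordinates on $X_\sigma$. The rational function $h_\sigma(S)$ is the sum of $[w]$ over the weights of the boxes of $S$ on $X_\sigma$, and $\overline{[w]}=[-w]$.

\begin{mydef}
Let $\bF_\alpha$ be the space of all $\KK$-valued functions on the shapes of class $\alpha\in K(X)$. The \emph{twisted Hall algebra of shapes} is $\bF_X=\bigoplus_\alpha\bF_\alpha$, with the product \eqref{product}.
\end{mydef}

The denominators in \eqref{product} are defined by Lemma \ref{shapes}. The subshapes of a given class form the fixed locus of a Quot scheme. This locus is projective, and its tangent spaces vanish by the same lemma, so the sum is finite. The product is associative because $\chi$ is biadditive.

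Two shapes have the same \emph{form} if their connected components can be matched so that corresponding components are translates of each other. They then have the same underlying sheaf. We topologize $\bF_\alpha$ by taking, as basic neighborhoods of zero, the spaces of functions vanishing on all shapes of finitely many given forms.

Let $\Lambda_T$ be the polynomial algebra over $H_T$ on symbols $\tau_k(L)$, where $k\geq0$ and $L$ is an equivariant line bundle. Put $\Lambda=\Lambda_T\otimes_{H_T}\KK$. A graded sheaf $F$ defines a homomorphism $\Lambda\to\KK$, $P\mapsto P(F)$, by
\[
\tau_k(L)(F)=\sum_w n_w\frac{w^k}{k!},\qquad\text{where }\chi(\cO,F\otimes L)=\sum_w n_w[w].
\]
This homomorphism depends only on the dimension function $\gamma$ of $F$, and we denote its kernel by $\m_\gamma$. The power sums determine the $n_w$. By Lemma \ref{simples}(2), \emph{distinct dimension functions therefore give distinct maximal ideals}. We define $\theta_\alpha(P)\in\bF_\alpha$ by $S\mapsto P(S)$.

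\section{Cohomological Hall algebras}

We now recall the COHA of $X$, and then study its analogue for $\cC_N$. Throughout, $H(-)$ denotes Borel--Moore homology, with rational coefficients unless others are shown. For virtual classes and virtual pullbacks we refer to \cite{Kh}.

\subsection{The COHA of $X$}

The derived stack $\fM_\alpha$ has tangent complex $\RHom(F,F)[1]$, and is quasi-smooth. For $\bal=(\alpha_1,\dots,\alpha_s)$ with sum $\alpha$, let $\fF_\bal$ be the derived stack of filtered sheaves with factors $F_1,\dots,F_s$ of these classes. Here $F_1$ is a quotient and $F_s$ a subsheaf. In the diagram
\[
\fM_{\alpha_1}\times\dots\times\fM_{\alpha_s}\xleftarrow{\ q\ }\fF_\bal\xrightarrow{\ p\ }\fM_\alpha
\]
the map $q$ is quasi-smooth and $p$ is projective. Their relative tangent complexes are iterated extensions of the $\RHom(F_i,F_j)[1]$ and of the $\RHom(F_j,F_i)$ respectively, for $i<j$. The Hall product is $p_*q^!$, and it is associative \cite{KV,PS}.

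From now on $U$ denotes a $T$-stable quasi-compact open substack of $\fM_\alpha$. We put
\[
\bH(U)=H^T(U)\otimes_{H_T}\KK,\qquad\bH_\alpha=\varprojlim_U\bH(U),\qquad\bH_X=\bigoplus_\alpha\bH_\alpha,
\]
and give $\bH_\alpha$ the inverse limit topology. The product is continuous, since $p^{-1}(U)$ is quasi-compact.

The symbol $\tau_k(L)$ acts as the equivariant class $\ch_k R\Gamma(X,F\otimes L)$, where $F$ is the universal sheaf. By base change and the projection formula, the classes $[P]_\alpha=P\cap[\fM_\alpha]^\vir$ satisfy
\begin{equation}\label{flagclass}
[P_1]_{\alpha_1}*\dots*[P_s]_{\alpha_s}=p_*\big(P_1(F_1)\cdots P_s(F_s)\cap[\fF_\bal]^\vir\big).
\end{equation}
Linear combinations of such products with all $\alpha_j$ elementary will be called \emph{spherical}. They form a $\Lambda$-submodule, because $\tau_k(L)$ is additive in exact sequences.

\subsection{The COHA of $\cC_N$}

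For a dimension vector $d$ on $\cP_N$, let $\fN_d$ be the open substack of the derived stack of equivariant sheaves formed by the objects of $\cC_N$ of dimension $d$. Its tangent complex is $\RHom_0(F,F)[1]$. The formula $p_*q^!$ makes $\bigoplus_dH(\fN_d)$ an associative algebra, and the analogue of \eqref{flagclass} holds.

Let $R_d$ be the space of representations of the Hasse diagram of $\cP_N$, and let $G_d=\prod_v\GL_{d_v}$. The elements above a given element of $\cP_N$ form a product of at most two chains. Hence the classical truncation of $\fN_d$ is $[Z_d/G_d]$, where $Z_d\subset R_d$ is defined by the commutativity of the unit squares.

\begin{prop}\label{torsionfree}
The pushforward $H^{G_d}(Z_d)\to H^{G_d}(R_d)$ is injective.
\end{prop}

\begin{proof}
Put $\delta_i(w)=N-w_i$ if $w_i$ is finite, and $\delta_i(w)=0$ otherwise. Define the \emph{height}
\[
h(w)=\max_{i\neq1}\delta_i(w).
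\]
Along an arrow $h$ drops by $0$ or $1$. From the source of a unit square to its target it drops by exactly $1$.

Each level set of $h$ spans a path in the Hasse diagram. Indeed, the level $0$ is the chain formed by the $\ray{t}{1}$ and $c$. A level $k\geq1$ consists of a segment in the quadrant with coordinates $(w_1,w_2)$, a hook in each of the quadrants $(w_2,w_3),\dots,(w_{n-1},w_n)$, and a segment in the quadrant $(w_n,w_1)$. These pieces are joined end to end at the points $\ray{N-k}{i}$, $2\leq i\leq n$.

Write $R_d=R'\times R''$, where $R'$ corresponds to the arrows preserving $h$. These form a union of quivers of type $A$, so $G_d$ has finitely many orbits on $R'$. Each of the two paths around a square contains exactly one arrow of $R''$. The fiber $Z_x\subset R''$ of $Z_d$ over $x\in R'$ is therefore a linear subspace.

Over the orbit of $x$, both $Z_d$ and $R_d$ are homogeneous vector bundles. The group $\Aut(x)$ is an extension of a product of general linear groups by a unipotent group. So both equivariant homology groups lie in even degrees, and are free of rank one over the polynomial ring $H^*(B\Aut(x))$. The pushforward between them is multiplication by the Euler class of $R''/Z_x$. This class is non-zero, since the cocharacter $t\mapsto(t^{h(w)})_w$ of $\Aut(x)$ acts on $R''$ with weight $-1$.

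Order the orbits so that their partial unions are closed. By parity, the resulting long exact sequences for $Z_d$ and for $R_d$ break into short ones. The claim follows by induction on the number of orbits.
\end{proof}

For generation we need the following observation.

\begin{lem}\label{tower}
Let $d\colon\cP_N\to\{0,\dots,r\}$ be non-decreasing, with $d_c=r$. Suppose that for some $j$ it takes only the values $0$ and $r$ at the points $\ray{t}{j}$. Then the variety of increasing families of subspaces $E_w\subset\CC^r$ with $\dim E_w=d_w$ is a $\GL_r$-equivariant tower of Grassmann bundles. Its equivariant cohomology is generated by the Chern classes of the $E_w$.
\end{lem}

\begin{proof}
We may take $j=1$. Each $w\neq c$ has a unique index $i$ with $w_i<\infty=w_{i+1}$. Let $w^+$ be obtained by raising $w_i$, and $w^-$ by lowering $w_{i-1}$, by one step in the chain $-N<\dots<N-1<\infty$. We put $E_{w^-}=0$ if $w_{i-1}=-N$. Every arrow has the form $w\to w^+$ or $w^-\to w$, so the conditions on the family are
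\[
E_{w^-}\subset E_w\subset E_{w^+}\qquad(w\neq c).
\]
The spaces at $c$ and at the $\ray{t}{1}$ are prescribed, and the conditions for $w=\ray{t}{1}$ hold automatically.

Choose the other $E_w$ for $i=2,\dots,n,1$ in turn. For each $i$ let $w_i$ decrease, and for each $w_i$ let $w_{i-1}$ increase. When $w$ is reached, $E_{w^-}$ and $E_{w^+}$ have been chosen. They are nested, since the earlier conditions give $E_{w^-}\subset E_{(w^-)^+}\subset E_{w^+}$. The choice of $E_w$ is thus a Grassmann bundle of $E_{w^+}/E_{w^-}$.
\end{proof}

\begin{prop}\label{localgen}
The algebra $\bigoplus_dH(\fN_d)$ is generated by the homology of the stacks $B\Gm$ of the simple objects $S_v$.
\end{prop}

\begin{proof}
Let $\mathcal{S}$ be the subalgebra they generate.

\emph{Step 1. We have $\phi\cap[\fN_d]^\vir\in\mathcal{S}$ for every polynomial $\phi$ in the Chern classes of the bundles $F_v$.} Fix a total order on $\cP_N$ refining $\leq$. Each $F$ has a unique filtration with factors $S_v^{d_v}$ in which later vertices give subobjects. By Lemma \ref{simples}(1) the corresponding map $p$ is \'etale, so it is an isomorphism of derived stacks. This reduces us to $d$ supported at one vertex. Then $\fN_d=B\GL_{d_v}$, and the pushforward from the stack of complete flags is surjective.

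\emph{Step 2. Layers.} Let $\lambda$ run first over the vertices $v\neq c$ in the chosen order, and then over the integers $t=-N,\dots,N$. The \emph{layer} $v$ consists of the objects cogenerated at $v$. The \emph{layer} $t$ consists of the torsion-free objects with $E_{\ray{t-1}{1}}=0$ and $E_{\ray{t}{1}}=E_c$. Lemma \ref{ext2} gives
\begin{equation}\label{layers}
\Ext^2_0(E,E')=0\quad\text{for $E$ in the layer $\lambda$ and $E'$ in a layer $\lambda'\leq\lambda$.}
\end{equation}
The objects of a layer having a given dimension vector thus form a smooth open substack. It is the quotient by $\GL_r$ of a variety as in Lemma \ref{tower}. For the layer $t$ this is clear. For the layer $v$, frame $E_v$ and extend the family of subspaces by $E_w=\CC^r$ for $w\not\leq v$. The lemma then applies with any $j$ such that $v_j=\infty$. The cohomology of each layer is therefore generated by Chern classes.

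\emph{Step 3. The canonical filtration.} For $F\in\cC_N$, let $F^v$ be the largest subobject supported on $v$ and the vertices preceding it. Let $F^t$ consist of the vectors whose image in $F_c$ comes from $F_{\ray{t}{1}}$. The factor at $v$ of this increasing filtration has its socle at $v$, so it lies in the layer $v$. The factor at $t$ lies in the layer $t$ by construction.

Let $G^\lambda$ be any filtration of $F$ whose factors have the dimension vectors of objects of the respective layers. If $G^\mu=F^\mu$ for all $\mu<\lambda$, then
\begin{equation}\label{extremal}
G^\lambda\subset F^\lambda.
\end{equation}
For $\lambda=v$ this follows from the support of $G^v$. For $\lambda=t$, the factor of $G$ is torsion-free and has the same dimension at $\ray{t}{1}$ as at $c$, so $G^t_c$ comes from $F_{\ray{t}{1}}$.

If the factors of $G$ actually lie in the layers, we also have $F^\lambda\subset G^\lambda$. Indeed, $F/G^v$ has no socle at or before $v$, and $F/G^t$ is torsion-free and vanishes at $\ray{t}{1}$. In that case $G$ is the canonical filtration.

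\emph{Step 4. Induction over strata.} Call the sequence $\mathbf d=(d^\lambda)$ of dimension vectors of the canonical factors the \emph{type} of $F$. Let $\ell(\mathbf d)$ be the sequence of total dimensions of the $F^\lambda$, and order these sequences lexicographically. Let $\fF_{\mathbf d}$ be the stack of filtrations with factors of dimensions $d^\lambda$. Let $\fF^\circ_{\mathbf d}$ be its open substack where the factors lie in the layers.

By \eqref{extremal}, the points of $\fF_{\mathbf d}$ outside $\fF^\circ_{\mathbf d}$ map to objects whose sequence is greater than $\ell(\mathbf d)$. So the locus $Y_{\geq\ell}\subset\fN_d$ where the sequence is at least $\ell$ is a finite union of images of the proper maps $p$, and is closed. The map
\[
p\colon\coprod_{\ell(\mathbf d)=\ell}\fF^\circ_{\mathbf d}\longrightarrow Y_{\geq\ell}\setminus Y_{>\ell}
\]
is proper with one-point fibers, and so induces an isomorphism in homology.

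By \eqref{layers}, $\fF^\circ_{\mathbf d}$ is an iterated vector bundle stack over a product of layers. It is smooth, and by Step 2 its homology is spanned by the restrictions of the classes $\prod_\lambda\phi_\lambda\cap[\fF_{\mathbf d}]^\vir$. These classes push forward to $H(Y_{\geq\ell})$, and their images in $H(\fN_d)$ lie in $\mathcal{S}$ by Step 1. We conclude by descending induction on $\ell$, using the exact sequence
\[
H(Y_{>\ell})\to H(Y_{\geq\ell})\to H(Y_{\geq\ell}\setminus Y_{>\ell}).\qedhere
\]
\end{proof}

\begin{rmk}
Between different copies of $\cP$ the complex $\RHom_0$ vanishes. By the K\"unneth formula, Propositions \ref{torsionfree} and \ref{localgen} therefore hold for graded sheaves.
\end{rmk}

\section{Localization}

In this section we pass from $\cC_N$ to $\bH_X$, working at one maximal ideal of $\Lambda$ at a time.

\subsection{Fixed loci and multiplicities}

Let a torus $B$ act linearly on a quasi-projective scheme $Y$, and let $\eta$ be a homomorphism from its character group to $\KK$. Let $B_\eta\subset B$ be the subtorus whose character group is the image of $\eta$, and let $Y^\eta$ be its fixed scheme. We use two standard theorems.
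\begin{enumerate}
\item[(L1)] The pushforward $H^B(Y^\eta)\to H^B(Y)$ becomes an isomorphism on inverting the characters not killed by $\eta$ \cite{GKM}.
\item[(L2)] If $Y$ has an equivariant quasi-smooth structure, this isomorphism takes $e(\nu_Y)^{-1}\cap[Y^\eta]^\vir$ to $[Y]^\vir$ \cite{GP,AKLPR}. Here $\nu_Y$ is the moving part of the tangent complex for $B_\eta$, and the fixed part is the tangent complex of $Y^\eta$.
\end{enumerate}

Let $x$ be a smooth point of $Y^\eta$, and let $a\in H^B(Y)$. Restrict $a$ to $B_\eta$, apply the inverse of (L1), and evaluate at $\eta$. The result lies in $H(Y^\eta;\KK)$. We denote by $\mu_{x,\eta}(a)$ the coefficient in it of the fundamental class of the component through $x$. For isolated fixed points this is the equivariant multiplicity of \cite{Br}. It has the following properties.
\begin{enumerate}
\item[(M1)] It is compatible with homomorphisms of tori, and with pushforward from an invariant closed subscheme containing $Y^\eta$.
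\item[(M2)] If $f\colon Y'\to Y$ is smooth and equivariant, and $x'\in Y'^\eta$ lies over $x$, then $\mu_{x',\eta}(f^*a)$ equals $\mu_{x,\eta}(a)$ divided by the product of the non-zero weights of the relative tangent space at $x'$.
\end{enumerate}
The first is immediate from the definition. The second is the self-intersection formula for the regular embedding $Y'^\eta\subset f^{-1}(Y^\eta)$.

\subsection{Framed sheaves}

Given $U$, choose an equivariant line bundle $L$ such that $F\otimes L$ is globally generated and has no higher cohomology for all $F\in U$. Let $r=\chi(F\otimes L)$. Then $U=[Q/\GL_r]$, where $Q$ parametrizes sheaves together with a basis of $H^0(F\otimes L)$. It is open in a derived Quot scheme.

Let $T_r\subset\GL_r$ be the diagonal torus, and let $\KK[\xi]=\KK[\xi_1,\dots,\xi_r]$ be the cohomology of $BT_r$. We have
\[
\bH(Q):=H^{T\times T_r}(Q)\otimes_{H_T}\KK=\bH(U)\otimes_\Lambda\widetilde\Lambda,\qquad\widetilde\Lambda=\Lambda\otimes_{\KK[\xi]^{\mathfrak S_r}}\KK[\xi].
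\]
Here the $k$th power sum maps to $k!\,\tau_k(L)$ for $1\leq k\leq r$. The algebra $\widetilde\Lambda$ is finite and free over $\Lambda$. The module $\bH(U)$ is finitely generated over $\KK[\xi]^{\mathfrak S_r}$, so $\Lambda$ acts on it through a finitely generated $\KK$-algebra.

A point $z\in\KK^r$ and the inclusion $M\subset\KK$ define a homomorphism $\eta$ for the torus $T\times T_r$. We write $A_z$, $Q^z$ and $\mu_{x,z}$ for the corresponding subtorus, fixed locus and multiplicity. A framed sheaf has no automorphisms. Hence $Q^z$ parametrizes graded sheaves, with underlying sheaf in $U$, together with a homogeneous basis of weights $z_1,\dots,z_r$.

The scheme $Q^z$ is a finite disjoint union of open and closed subschemes $Q_\gamma$, indexed by the dimension function. Let $G_z\subset\GL_r$ be the centralizer of $z$. Then $[Q_\gamma/G_z]$ is open in the stack of graded sheaves. In the same way, the fixed loci in $\fF_\bal\times_{\fM_\alpha}Q$ parametrize graded filtrations.

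If $A_z$ acts trivially on a $T\times T_r$-scheme $Y$, multiplication $A_z\times T_r\to T\times T_r$ and evaluation at $\eta$ give a map
\[
\res_z\colon H^{T\times T_r}(Y)\to H^*(BA_z)\otimes H^{T_r}(Y)\to H^{T_r}(Y;\KK).
\]
It induces an isomorphism from $H^{T\times T_r}(Y)\otimes_{H_T}\KK$. To see this, choose a complement $B$ in $T_r$ to the identity component $A^\circ$ of $A_z\cap T_r$. Then $A_z\times B\to T\times T_r$ is an isogeny, and the map in question is the tensor product of $H^B(Y)$ with the isomorphism $H^*(BA_z)\otimes_{H_T}\KK\to H^*(BA^\circ;\KK)$ given by translation by $\eta$.

The map $\res_z$ respects pushforwards and virtual classes. It adds $w$ to the Chern roots of a bundle of weight $w$. In particular, on a family of graded sheaves $\tau_k(L')$ becomes
\begin{equation}\label{taylor}
\sum_w\sum_{j\leq k}\frac{w^{k-j}}{(k-j)!}\,\ch_j\big(R\Gamma(F\otimes L')_w\big).
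\end{equation}
If the family has dimension function $\gamma$, the elements of $\m_\gamma$ become sums of classes of positive degree.

\begin{lem}\label{support}
Let $\n$ be a maximal ideal of $\widetilde\Lambda$ containing all the $\xi_i-z_i$. If $\n\cap\Lambda=\m_\gamma$, then $\bH(Q)_\n\simeq H^{T_r}(Q_\gamma;\KK)_\n$. If $\n\cap\Lambda$ is not of this form, then $\bH(Q)_\n=0$.
\end{lem}

\begin{proof}
By (L1) and $\res_z$ we have $\bH(Q)_\n\simeq\bigoplus_{\gamma'}H^{T_r}(Q_{\gamma'};\KK)_\n$. Modulo the $\xi_i-z_i$, the module $H^{T_r}(Q_{\gamma'};\KK)$ is finite-dimensional and graded, so $\m_{\gamma'}$ acts nilpotently on it. By Nakayama's lemma its localization at $\n$ vanishes unless $\m_{\gamma'}\subset\n$.
\end{proof}

We will use the following construction twice. Fix $U$ and a maximal ideal $\m\subset\Lambda$ with $\bH(U)_\m\neq0$. By Lemma \ref{support}, $\m=\m_\gamma$ for a unique $\gamma$. Since $Q_\gamma$ is of finite type, there is an $N$ such that every graded sheaf in $U$ with dimension function $\gamma$ belongs to $\cC_N$. Let $d$ be the corresponding dimension vector, and choose $U'\supset U$ containing all the sheaves in $\fN_d$.

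Now choose $L$ afresh, for $U'$. This gives presentations $U'=[Q'/\GL_r]$ and $U=[Q/\GL_r]$. Let $z$ be a list of the weights of $H^0(F\otimes L)$ for $F\in\fN_d$, and let $\n=(\m_\gamma,\xi-z)$. There are open inclusions $Q_\gamma\subset Q^N_\gamma\subset Q'_\gamma$, where $[Q^N_\gamma/G_z]=\fN_d$. Put
\[
\mathcal{E}=H^{T_r}(Q^N_\gamma;\KK)=H^*(BT_r;\KK)\otimes_{H^*(BG_z)}H(\fN_d).
\]
By Lemma \ref{support}, restriction from $\bH_\alpha$ factors as
\begin{equation}\label{chain}
\bH_\alpha\to\bH(Q')_\n\to\mathcal{E}_\n\to\bH(Q)_\n=\bH(U)_\m\otimes_{\Lambda_\m}\widetilde\Lambda_\n .
\end{equation}
Note that $\widetilde\Lambda_\n$ is faithfully flat over $\Lambda_\m$.

\subsection{Spherical generation}

\begin{thm}\label{generation}
For every $a\in\bH_\alpha$ and every $U$ there is a spherical class with the same restriction to $U$ as $a$.
\end{thm}

\begin{proof}
The restrictions of spherical classes form a $\Lambda$-submodule of $\bH(U)$, and membership in it can be tested at each $\m$. By \eqref{chain} and faithful flatness, it suffices to show that spherical classes generate $\mathcal{E}_\n$ over $\widetilde\Lambda_\n$.

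The graded module $\mathcal{E}$ is finitely generated over $H^*(BT_r;\KK)$. For large $k$, its submodule $\mathcal{E}_{<-k}$ of elements of homological degree less than $-k$ is therefore contained in $\n\mathcal{E}$. The quotient $\overline{\mathcal{E}}=\mathcal{E}/\mathcal{E}_{<-k}$ is finite-dimensional, and $\n$ acts nilpotently on it. By Nakayama's lemma it is enough to generate $\overline{\mathcal{E}}$.

For a sequence $\bga=(\gamma_1,\dots,\gamma_s)$ of dimension functions, let $Y_\bga\to Q^N_\gamma$ be the derived scheme of graded filtrations with these factors. By Proposition \ref{localgen}, $\mathcal{E}$ is generated over $H^*(BT_r;\KK)$ by the homogeneous classes
\[
b=p_*\big(\phi\cap[Y_\bga]^\vir\big).
\]
Here each $\gamma_j$ is the dimension function of a simple object $S_{v_j}$, and $\phi$ is a monomial in the classes $c_1((F_j)_{v_j})$. We will find a spherical class whose image in $\overline{\mathcal{E}}$ is a non-zero multiple of $b$ plus terms of lower degree. Induction on the degree then finishes the proof.

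Let $\bal$ be the sequence of elementary classes underlying $\bga$. For $P\in\Lambda^{\otimes s}$, apply (L2) to $\fF_\bal\times_{\fM_\alpha}Q'$. The image of the spherical class $p_*(P\cap[\fF_\bal]^\vir)$ is then the finite sum
\begin{equation}\label{sum}
\sum_{\bga'}p_*\big(\res_z(P\,e(\nu)^{-1})\cap[Y_{\bga'}]^\vir\big)
\end{equation}
over the sequences $\bga'$ lying over $\bal$ for which $Y_{\bga'}$ is non-empty. The class $\res_z e(\nu)^{-1}$ has a non-zero constant term, which depends only on $\bga'$.

The functions $l\mapsto\binom{l}{j}w^{l-j}$ of $l\geq0$, for distinct pairs $(w,j)$, are linearly independent. By \eqref{taylor}, each class $\ch_j(R\Gamma(F\otimes L')_w)$ therefore comes from $\Lambda$, modulo classes of any prescribed high degree. By Lemma \ref{simples}(2) this applies to $c_1(F_v)$. So there is $P_0\in\Lambda^{\otimes s}$ which becomes $\phi$ on $Y_\bga$, modulo classes of high degree.

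The sequences $\bga'$ define distinct maximal ideals of $\Lambda^{\otimes s}$. By the Chinese remainder theorem we may choose $P$ congruent to $P_0$ modulo a high power of the ideal of $\bga$, and to $0$ modulo high powers of the others. The terms of \eqref{sum} with $\bga'\neq\bga$ then vanish in $\overline{\mathcal{E}}$, and the remaining term has the required form.
\end{proof}

\subsection{Evaluation on shapes}

Let $S$ be a shape of class $\alpha$. Choose $U$ containing it, a presentation $Q$, and a homogeneous basis of $H^0(S\otimes L)$, with weights $z$. This gives a point $x\in Q^z$. By Lemma \ref{shapes}, the derived scheme $Q^z$ is smooth at $x$. For $a\in\bH_\alpha$ we put
\[
\Phi(a)(S)=e(\nu_{Q,x})\,\mu_{x,z}(a|_U),
\]
where $e(\nu_{Q,x})\in\KK^\times$ is the alternating product of the weights of $\nu_Q$ at $x$.

\begin{prop}\label{homomorphism}
The number $\Phi(a)(S)$ does not depend on the choices. The map $\Phi\colon\bH_X\to\bF_X$ is a continuous algebra homomorphism, and $\Phi([P]_\alpha)=\theta_\alpha(P)$ for all $\alpha$ and $P$.
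\end{prop}

\begin{proof}
First let $a$ be a product \eqref{flagclass}, and put $Y=\fF_\bal\times_{\fM_\alpha}Q$. The points of $Y^z$ over $x$ are the chains of subshapes of $S$ with factors $S_1,\dots,S_s$ of classes $\alpha_1,\dots,\alpha_s$. At such a point the relative tangent complex of $Y\to Q$ is built from the $\RHom(S_j,S_i)$ with $i<j$. By Lemma \ref{shapes} its fixed part vanishes. The proper map $Y^z\to Q^z$ is therefore finite and \'etale over a neighborhood of $x$, and the virtual classes there are fundamental classes. Now (L2) gives
\[
\Phi(a)(S)=\sum_{\text{chains}}\frac{P_1(S_1)\cdots P_s(S_s)}{\prod_{i<j}e(S_j,S_i)}=\big(\theta_{\alpha_1}(P_1)\star\dots\star\theta_{\alpha_s}(P_s)\big)(S).
\]
The right side involves no choices. By Theorem \ref{generation}, $\Phi(a)(S)$ is independent of the choices for every $a$.

The shapes of finitely many forms lie in a single $U$, so $\Phi$ is continuous. Finally, $\Phi(a*a')(S)$ and $(\Phi(a)\star\Phi(a'))(S)$ depend only on the restrictions of $a$ and $a'$ to suitable quasi-compact open substacks. They agree for spherical classes, hence always.
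\end{proof}

\begin{prop}\label{injective}
For every $U$ there are finitely many forms with the following property: if $\Phi(a)$ vanishes on all shapes of these forms, then $a|_U=0$. The forms may be chosen so that every connected component is a point, a line bundle on a boundary curve, or a line bundle.
\end{prop}

\begin{proof}
Choose a maximal ideal containing each of the finitely many associated primes of $\bH(U)$. Then $\bH(U)$ injects into the sum of its localizations at these ideals. So it suffices to find, for one ideal $\m$, a form on which the vanishing of $\Phi(a)$ forces $a=0$ in $\bH(U)_\m$. We use the notation of \eqref{chain}.

Let $F_0=\bigoplus_vS_v^{d_v}$ be the semisimple object of $\fN_d$, and let $k$ be its number of summands. For $y\in\KK^k$, let $F_y$ be obtained by translating the $j$th summand by $y_j$. Since $\KK/M$ is infinite, there is a Zariski dense set of $y$ for which the summands of $F_y$ lie in distinct copies of $\cP$. For these $y$ the sheaves $F_y$ are shapes, all of the same form. Suppose that $\Phi(a)$ vanishes on them.

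By (L1) we can write $g\cdot a=i_*b$ in $\bH(Q')$, where $i$ is the inclusion of $Q'^z$ and $g\in\KK[\xi]$ satisfies $g(z)\neq0$. The class $a$ is invariant under the Weyl group of $G_z$. After replacing $g$ by the product of its conjugates and averaging $b$, we may assume that $g$ and $b$ are invariant too. The restriction of $\res_zb$ to $Q^N_\gamma$ then comes from a class
\[
b_0\in H(\fN_d;\KK)=H^{G_d}(Z_d;\KK).
\]
The pushforward of $b_0$ to $R_d$ is $\pi\cap[R_d]$, where $\pi$ is a polynomial on the Lie algebra $\KK^k$ of the maximal torus $T_d\subset G_d$.

Frame $F_0$ by a basis of weights $z$ which is a union of bases for the summands. This gives a point $x\in Q^N_\gamma$, and an embedding $T_d\subset T_r$ whose image fixes $x$. We thereby regard $y$ as an element of $\KK^r$. As a point of $Q'^{z+y}$, $x$ represents $F_y$.

The scheme $Q'$ embeds equivariantly in a projective space, so $Q'^{z+y}\subset Q'^z$ for $y$ outside finitely many hyperplanes. For such $y$ in our dense set, (M1) gives
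\[
\mu_{x,y}(\res_zb)=\mu_{x,z+y}(b)=g(z+y)\,\mu_{x,z+y}(a)=0 .
\]
The first of these multiplicities is taken for the action of $T_d$ on $Q^N_\gamma$.

The fiber product of $Q^N_\gamma$ and $Z_d$ over $[Z_d/G_d]$ is smooth over both factors. It has a point over $(x,0)$ which is fixed by the diagonal action of $T_d$. Applying (M2) to the two projections, we obtain $\mu_{0,y}(b_0)=0$ on $Z_d$.

The Hasse diagram has no loops, so $R_d^y=0$ for general $y$. Then $\mu_{0,y}(b_0)$ is $\pi(y)$ divided by the product of the weights of $R_d$. Thus $\pi$ vanishes on a dense set, and $b_0=0$ by Proposition \ref{torsionfree}. Since $g\notin\n$, the image of $a$ in $\mathcal{E}_\n$ is zero. By \eqref{chain} and faithful flatness, so is its image in $\bH(U)_\m$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $X$ be a smooth projective toric surface.
\begin{enumerate}
\item There is a unique continuous algebra homomorphism $\Phi\colon\bH_X\to\bF_X$ with $\Phi([P]_\alpha)=\theta_\alpha(P)$ for all $\alpha$ and $P$.
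\item $\Phi$ is injective, and is a homeomorphism from each $\bH_\alpha$ onto its image.
\item Its image is the closure, in each degree, of the subalgebra generated by the $\theta_\alpha(P)$ with $\alpha$ elementary.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition \ref{homomorphism} and Theorem \ref{generation}. Part (2) is Proposition \ref{injective}. Since $\bH_\alpha$ is complete and $\bF_\alpha$ is Hausdorff, the image is closed. Part (3) now follows from Theorem \ref{generation}.
\end{proof}

\begin{rmk}
Let $X^\circ\subset X$ be a $T$-stable open subset, such as $\mathbb{A}^2$, $T^*\PP^1$, or the resolution of a singularity of type $A$. The sheaves supported in $X^\circ$ form an open substack, and are closed under subquotients and extensions. The support of a graded sheaf is determined by its dimension function, so in \eqref{chain} we may take $U'$ inside this substack whenever $U$ is. Theorems \ref{generation} and \ref{main} therefore hold, with the same proofs, for properly supported sheaves on $X^\circ$ and the shapes supported there.
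\end{rmk}

\section{Del Pezzo surfaces and the non-equivariant limit}

In this section we assume that $-K_X$ is ample, and use it as the polarization. If $F,F'$ are Gieseker semistable of the same positive dimension, and the reduced Hilbert polynomial of $F'$ is at least that of $F$, then
\begin{equation}\label{serre}
\Ext^2(F,F')=\Hom(F',F\otimes\omega_X)^*=0 .
\end{equation}
The same holds if $F$ is pure and $F'$ has smaller dimension.

The next lemma is proved for one-dimensional sheaves on $\PP^2$ in \cite{KLMP}, by Beauville's diagonal argument \cite{Be}. We repeat the proof, which works in general.

\begin{lem}\label{taut}
For sheaves of positive dimension, the semistable locus $\fM^{ss}_\alpha$ is smooth, and its cohomology is generated by the $\tau_k(L)$.
\end{lem}

\begin{proof}
Smoothness follows from \eqref{serre}. For $l\gg0$, consider the pairs $(F,s)$ where $F$ is semistable and $s\in H^0(F(l))$ is non-zero and factors through no proper subsheaf with the same reduced Hilbert polynomial. They have a projective fine moduli space $W$ \cite{LP}. It is open in a vector bundle over $\fM^{ss}_\alpha$, and the codimension of its complement tends to infinity with $l$. So it suffices to prove the claim for $W$.

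On $W\times W$, take the cone of the map $\RHom(F_1,F_2)\to H^0(F_2(l))$ defined by $s_1$. By the condition on $s_1$ and by \eqref{serre}, it is a vector bundle, of rank $\dim W$. Its section $s_2$ vanishes exactly on the diagonal. Since $K(X\times X)=K(X)\otimes K(X)$ and $K(X)$ is spanned by line bundles, the Chern classes of this bundle are polynomials in the tautological classes of the two factors. The same is then true of the class of the diagonal, and the claim follows.
\end{proof}

The stack of sheaves of length one has classical truncation $X\times B\Gm$, and virtual class $c_1(X)\cap[X\times B\Gm]$. The map $\Phi$ is $\Lambda$-linear, so it takes $P\cap[X\times B\Gm]$ to the function
\begin{equation}\label{box}
S\mapsto-\frac{P(S)}{m_\sigma+m'_\sigma},\qquad\text{$S$ a single box on the chart $X_\sigma$.}
\end{equation}

\begin{thm}\label{delpezzo}
Let $X$ be a toric del Pezzo surface, and let $\mathcal{H}^T_X=\bigoplus_{\alpha,i}H^T_i(\fM_\alpha)$ be its equivariant COHA over $H_T$.
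\begin{enumerate}
\item The map $\mathcal{H}^T_X\to\bH_X\to\bF_X$ is injective.
\item In each degree $(\alpha,i)$, its image is the closure of the $\QQ$-span of the products, of that degree, of the functions $\theta_\beta(P)$ and \eqref{box}. Here $\beta\in K(X)$ is arbitrary, $P\in\Lambda_T$ is homogeneous, and each function is given the degree of the class from which it comes.
\item The non-equivariant COHA of $X$ is $\mathcal{H}^T_X/M\mathcal{H}^T_X$.
\end{enumerate}
\end{thm}

\begin{proof}
Filter a sheaf by the dimension of support, and refine by Harder--Narasimhan filtrations. Let $U_l\subset\fM_\alpha$ consist of the sheaves whose torsion-free quotients have slope at least $-l$, and whose torsion subsheaves have Euler characteristic at most $l$. These two conditions are open and depend only on the Harder--Narasimhan type. The $U_l$ exhaust $\fM_\alpha$.

Each $U_l$ is quasi-compact, by the boundedness theorems of \cite[\S\S1.7, 3.3]{HL}. Indeed, the first condition bounds the slopes of the torsion-free quotient and the degree of the torsion. The second bounds the Euler characteristic of the torsion-free quotient from below, so these quotients form a bounded family. The torsion then has finitely many possible Hilbert polynomials, and the second condition bounds it as well.

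Order the finitely many types in $U_l$ lexicographically, starting with the maximal destabilizing subsheaf. If a filtration has the numerical invariants of one of these types, then either it is the Harder--Narasimhan filtration or the sheaf has a greater type. By \eqref{serre}, the stack of Harder--Narasimhan filtrations of a given type is an iterated vector bundle stack. Its base is a product of stacks $\fM^{ss}_\beta$ and of a stack of zero-dimensional sheaves.

By \cite[Theorem B]{MMSV}, the non-equivariant COHA of zero-dimensional sheaves on a smooth projective surface is generated by $H(X\times B\Gm)$. Combine this with Lemma \ref{taut}, and argue as in Step 4 of the proof of Proposition \ref{localgen}. We find that $H(U_l)$ is spanned by restrictions of products of the classes $[P]_\beta$ and $P\cap[X\times B\Gm]$. In particular it lies in even degrees.

By parity, $H^T(U_l)$ is free over $H_T$, and its reduction modulo $M$ is $H(U_l)$. By the graded Nakayama lemma it is spanned by the equivariant lifts of the same products. Freeness gives $H^T(U_l)\subset\bH(U_l)$. Passing to the limit and using Theorem \ref{main}, we obtain (1) and (2).

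For (3), the Koszul complex of a basis of $M$ acting on $H^T(U_l)$ is a resolution of $H(U_l)$. Its terms are finite-dimensional in each degree, so it remains exact in the inverse limit.
\end{proof}

\section{Examples}

We end with two computations in $\bF_X$. By Theorem \ref{main} they are also computations in the COHA.

\subsection{Point sheaves}

Fix a chart whose coordinates have weights $m,m'$. Let $f,g$ be functions on single boxes, written on this chart as functions of the weight. By \eqref{euler}, on a pair of boxes of weights $z,z'$ with $z-z'\notin M$ we have
\[
f\star g=f(z)g(z')\zeta(z-z')+f(z')g(z)\zeta(z'-z),\qquad\zeta(u)=\frac{(u-m)(u-m')}{u(u-m-m')}.
\]
Up to conventions, this is the shuffle product of \cite{SV1}. The domino with weights $z$ and $z+m$ has only one subshape of length one, and the value there is
\[
f(z)\,g(z+m)\,\frac{2(m+m')}{2m+m'}.
\]
Thus the zero $\zeta(m)=0$ of the shuffle kernel reflects the fact that the generator of a domino does not span a subsheaf over $\fun$.

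\subsection{The projective plane}

Let $t=(t_0,t_1,t_2)$ be the weights of the homogeneous coordinates of $\PP^2$. The subshapes of $\cO$ of class $\beta=[\cO(-k)]$ are the ideals of the monomial curves $C_I$, where $I\in\ZZ^3_{\geq0}$ and $|I|=k$. For $\alpha=[\cO]-\beta$ we get
\[
\big(\theta_\alpha(P)\star\theta_\beta(P')\big)(\cO)=\sum_{|I|=k}\frac{P(\cO_{C_I})\,P'(\cO(-C_I))}{\prod_{|J|=k,\,J\neq I}(J-I)\cdot t}.
\]
For $k=1$ the three terms are the extensions $\cO(-1)\hookrightarrow\cO\twoheadrightarrow\cO_{D_i}$ used in the last example of \cite{JS}. For $k=3$ one of the quotients is the structure sheaf of the coordinate triangle, the simplest of the cycles classified there.

By Proposition \ref{injective}, a class is determined by its values on direct sums of points and of line bundles on $X$ or on the $D_i$. This example shows that such sums are not closed under taking quotients. It is the passage to all shapes that gives the product in the COHA the closed form \eqref{product}.

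\end{document}
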